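\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumerate,a4wide}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\ssm}{\smallsetminus}
\newcommand{\EXP}{\mathsf{EXPTIME}}
\newcommand{\defn}[1]{\textsl{#1}}
\newcommand{\para}[1]{\bigskip\noindent\textbf{\underline{#1.}}}
\newcommand{\port}[1]{\langle #1\rangle}
\newcommand{\nin}{\mathsf{in}}
\newcommand{\nmid}{}\renewcommand{\nmid}{\mathsf{mid}}
\newcommand{\nout}{\mathsf{out}}

\title{Wall polytopes and the complexity of Shannon inequalities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
An information inequality is of Shannon type when it holds for all polymatroids, which can be tested by a linear program of exponential size. We prove that this decision problem is $\EXP$-complete, and that it requires time $2^{\Omega(n)}$ for $n$ variables. The same holds for the implication problems of polymatroids and of semigraphoids, for the submodular extension problem, and for the polymatroid bound of database theory. The proofs assemble deformed permutahedra with prescribed walls from elementary Minkowski summands, following the construction of quotientopes from shard polytopes. They also give rays of the polymatroid cone with a doubly exponential ratio between two singleton values, which confirms a conjecture of L.~Csirmaz.
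\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

\para{Context}
A \defn{polymatroid} on a set $N$ with $n$ elements is a nondecreasing submodular function $h:2^N\to\R$ with $h(\varnothing)=0$~\cite{Edm70}. The joint entropies of $n$ random variables form a polymatroid, and a linear inequality between entropies is \defn{of Shannon type} if it holds for all polymatroids. As observed by R.~Yeung~\cite{Yeu97}, this is decided by a linear program with $2^n$ variables, on which automated provers of information inequalities are based. The inequality to be tested usually involves only a few of the $2^n$ entropies, so one may hope to avoid this exponential cost. We show that it cannot be avoided.

\para{Five decision problems}
A \defn{statement} is a triple $\sigma=(X,Y\mid Z)$ of disjoint subsets of $N$, with $X$ and $Y$ nonempty. A function $h$ \defn{satisfies} $\sigma$ if the conditional mutual information
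\[
\ell_h(\sigma):=h(X\cup Z)+h(Y\cup Z)-h(X\cup Y\cup Z)-h(Z)
\]
vanishes. In the following problems, subsets are written as bit vectors and all numbers are integers.
\begin{enumerate}[(A)]
\item \defn{Shannon inequalities.} Given a list of subsets $S$ with coefficients $c_S$, does $\sum_S c_S\,h(S)\ge0$ hold for all polymatroids $h$?
\item \defn{Polymatroid implication.} Given a list $\Sigma$ of statements and a statement $\sigma$, does every polymatroid satisfying $\Sigma$ satisfy $\sigma$? This is the implication of structural imsets~\cite{Stu05}.
\item \defn{Semigraphoid implication.} Does $\sigma$ follow from $\Sigma$ by the semigraphoid axioms~\cite{Pea88}?
\item \defn{Submodular extension.} Given values on a list of subsets, is there a submodular function on $2^N$ taking these values?
\item \defn{Polymatroid bound.} Given constraints $h(Y)-h(X)\le b_{X,Y}$, where $X\subseteq Y$ and $b_{X,Y}\ge0$, and a number $b$, is there a polymatroid $h$ satisfying them with $h(N)\ge b$? The maximum of $h(N)$ bounds the logarithm of the output size of a database query~\cite{ANS17}.
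\end{enumerate}

All five problems can be solved in time $2^{O(n)}$ times a polynomial in the input length. M.~Hannula~\cite{Han24} proved that the analogue of~(A) is $\mathsf{coNP}$-complete for normal polymatroids and polynomial for monotone functions, and polymatroids lie between these two classes. F.~Mat\'u\v{s}~\cite{Mat02} showed that derivations in~(C) can be exponentially long. For~(D), C.~Seshadhri and J.~Vondr\'ak~\cite{SV14} found minimal obstructions of exponential size, and U.~Bhaskar and G.~Kumar~\cite{BK20} left the complexity open. For~(E), S.~Im, B.~Moseley, H.~Ngo and K.~Pruhs~\cite{IMNP25} gave a polynomial algorithm for simple constraints and left the general case open. The analogue of~(B) for actual random variables is undecidable~\cite{Li23,KY22}, but this gives no information on polymatroids. We know of no earlier lower bound beyond $\mathsf{NP}$- or $\mathsf{coNP}$-hardness for any of the five problems. Our main result determines their complexity.

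\begin{theorem}[see Propositions~\ref{prop:BCDE} and~\ref{prop:A}]
\label{thm:main}
Problems \textup{(A)--(E)} are $\EXP$-complete under polynomial time many-one reductions, even for inputs with $O(n)$ subsets and with integers bounded by a polynomial in~$n$. Moreover, there is $c>0$ such that none of them can be solved in time $2^{cn}$ times a polynomial in the input length.
\end{theorem}

The last assertion is unconditional. Thus the exponential linear program is optimal, up to the constant in the exponent.

\para{Shard polytopes and wall polytopes}
The base polytope of a polymatroid is a deformed permutahedron~\cite{Pos09}, and a statement says that certain walls of the braid fan are absent from its normal fan~\cite{MPSSW09}. To refute an implication, one must therefore construct a polytope that has a given wall and avoids a given family of walls.

A.~Padrol, V.~Pilaud and J.~Ritter~\cite{PPR} solved a problem of this kind for the quotient fans of the weak order. They attach to each shard an elementary polytope, which creates this shard and no forbidden wall. Minkowski sums of these shard polytopes realize all quotient fans, and sums and differences give all deformed permutahedra. We take this principle from their work. The families of walls that we need are not unions of shards, so we use different summands.

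\begin{proposition}[see Proposition~\ref{prop:wallPolytope}]
For each wall $w$, there is an explicit deformed permutahedron, its \defn{wall polytope}, which has the wall $w$ and no other wall in the direction of $w$.
\end{proposition}

\para{Gluing along faces}
Wall polytopes allow us to store exponentially many independent numbers as parallel edge lengths of a single polytope. To compute with them, we prove in Theorem~\ref{thm:gluing} that a few statements on a larger ground set can force two deformed permutahedra to have equal faces, up to translation and relabeling. One such equality moves exponentially many numbers at once, while the hexagonal faces perform additions. In this way we simulate \defn{register systems}, which are uniform systems of linear constraints on functions of $m$ bits (see Definition~\ref{def:system}).

\begin{theorem}[see Theorem~\ref{thm:simulation}]
For any fixed register system, its cone of solutions on $m$ bits is a linear image of a face of the polymatroid cone on $O(m)$ elements, defined by $O(m)$ statements.
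\end{theorem}

Register systems express the acceptance of alternating machines, which yields Theorem~\ref{thm:main}.

\para{Elongated rays}
The description of the rays of the polymatroid cone is a problem of J.~Edmonds~\cite{Edm70}, see~\cite{LPP25} for recent constructions. Let $\lambda_n$ be the largest ratio between two nonzero singleton values of a polymatroid spanning such a ray. L.~Csirmaz~\cite{Csi26} proved that $\lambda_n=\Omega(n/\log n)$ and conjectured that it grows at least exponentially. The growth is in fact doubly exponential.

\begin{theorem}[see Proposition~\ref{prop:rays}]
There is $c>0$ such that $2^{2^{cn}}\le\lambda_n\le 2^{2^n}$ for all large~$n$.
\end{theorem}

\section{Preliminaries}

We write unions by juxtaposition, so that $Ka$ means $K\cup\{a\}$, and we denote by $\mathbf 1[\,\cdot\,]$ the indicator of a property. For disjoint sets $P$ and $D$, the \defn{box} $[P,PD]$ consists of the sets $S$ with $P\subseteq S\subseteq PD$.

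\subsection{Walls and deformed permutahedra}

Let $E$ be a finite set and $f:2^E\to\R$. For $a\notin S$, put $\partial_af(S):=f(Sa)-f(S)$. A \defn{wall} is a statement $(a,b\mid K)$ whose first two entries are singletons, and we identify it with $(b,a\mid K)$. Its \defn{direction} is the pair $ab$, and its \defn{length} is
\[
\ell_f(a,b\mid K)=\partial_af(K)-\partial_af(Kb).
\]
The function $f$ is \defn{submodular} if all lengths are nonnegative, and \defn{modular} if they all vanish. Any submodular function becomes a polymatroid after adding a suitable modular function.

A submodular function $f$ gives the \defn{heights} of the deformed permutahedron
\[
\Big\{p\in\R^E \;\Big|\; \sum_{a\in S}p_a\le f(S)-f(\varnothing)\text{ for all }S\subseteq E,\text{ with equality for }S=E\Big\}.
\]
Sums of functions correspond to Minkowski sums, differences to virtual polytopes, and modular functions to translations. The wall $(a,b\mid K)$ stands for the codimension one cones of the braid fan where the coordinates $a$ and $b$ tie and $K$ is the set of larger coordinates. Its length is the common lattice length of the dual edges. We use this dictionary as a guide, and write the proofs in terms of heights.

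\subsection{Semigraphoids and weightings}

The \defn{corners} of a statement $\sigma=(X,Y\mid Z)$ are the sets $Z$, $XZ$, $YZ$ and $XYZ$. Its \defn{walls} are the $(a,b\mid K)$ with $a\in X$, $b\in Y$ and $Z\subseteq K\subseteq XYZ\ssm ab$. For any orderings of $X$ and $Y$, we have the telescoping identity
\[
\ell_f(\sigma)=\sum_{i,j}\ell_f(x_i,y_j\mid Zx_1\dots x_{i-1}y_1\dots y_{j-1}).
\]
Hence, if $f$ is submodular, each wall of $\sigma$ has length at most $\ell_f(\sigma)$, and $f$ satisfies $\sigma$ if and only if all these walls have length zero.

A \defn{semigraphoid} is a set of walls which contains $(a,c\mid K)$ and $(a,b\mid Kc)$ whenever it contains $(a,b\mid K)$ and $(a,c\mid Kb)$. A statement holds in it when all its walls belong to it. This is equivalent to the usual axioms on statements, see~\cite[Sect.~2.2]{Stu05} and~\cite{MPSSW09}. The next definition lets us treat polymatroids and semigraphoids together.

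\begin{definition}
Let $\oplus$ denote either the sum or the maximum. A \defn{weighting} is a nonnegative function $\ell$ on the walls satisfying the \defn{hexagon relations}
\begin{equation}
\label{eq:hex}
\ell(a,b\mid K)\oplus\ell(a,c\mid K b)=\ell(a,c\mid K)\oplus\ell(a,b\mid K c).
\end{equation}
For a list $\Sigma$ of statements, we say that $\ell\le\varepsilon$ \defn{on} $\Sigma$ if $\ell(w)\le\varepsilon$ for all their walls $w$.
\end{definition}

\begin{example}
The lengths of a submodular function form a weighting for the sum. The function equal to $0$ on a semigraphoid and to $1$ elsewhere is a weighting for the maximum. The walls of weight zero in any weighting form a semigraphoid.
\end{example}

Each term on one side of~\eqref{eq:hex} is at most the sum of the two terms on the other side. Therefore
\begin{align}
|\ell(a,b\mid Kc)-\ell(a,b\mid K)|&\le\max\big(\ell(a,c\mid K),\,\ell(a,c\mid Kb)\big),\label{eq:context}\\
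|\ell(a,c\mid K)-\ell(a,b\mid K)|&\le\max\big(\ell(a,c\mid Kb),\,\ell(a,b\mid Kc)\big).\label{eq:rename}
\end{align}

\subsection{Alternating queue machines}

A \defn{machine} has finitely many states, each of which is existential, universal, accepting or rejecting. States of the last two kinds are \defn{halting}. A \defn{configuration} is a pair $(q,x)$ of a state and a word $x\in\{0,1\}^m$. For each nonhalting state $q$, bit $\alpha$ and index $k\in\{1,2\}$, the machine specifies a state $q'$ and a bit $\alpha'$. The \defn{$k$th successor} of $(q,\alpha v)$ is then $(q',v\alpha')$. The machine itself does not depend on $m$.

The \defn{accepted} configurations are defined inductively. They are those with an accepting state, those with an existential state and one accepted successor, and those with a universal state and both successors accepted.

\begin{lemma}
\label{lem:machines}
\begin{enumerate}[(i)]
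\item For each language $\mathcal L\in\EXP$, there are a machine, a state $q_0$ and a polynomial time map $\omega\mapsto x(\omega)\in\{0,1\}^m$, with $m\ge3$, such that all computation paths from $(q_0,x(\omega))$ are finite, and this configuration is accepted if and only if $\omega\in\mathcal L$. If $\mathcal L$ is decidable in time $2^{O(|\omega|)}$, one can take $m=O(|\omega|)$.
\item There is a machine whose two successors always coincide and which has, for each $k$, a configuration with $3\le m=O(k)$ from which it reaches a rejecting state after at least $2^k$ steps.
\end{enumerate}
\end{lemma}

\begin{proof}
By~\cite{CKS81}, deterministic time $2^{O(s)}$ equals alternating space $O(s)$. We may assume that the alternating Turing machine has one tape and binary branching, and a step counter on an extra track makes all its paths finite. Close the used part of the tape into a cycle, mark the head and the ends, and encode the cells by blocks of bits of constant length. The queue machine keeps three consecutive cells in its state, initially three additional blank cells, and the other cells in its queue. It rotates the tape, and performs a transition whenever the head is on the middle cell. This proves~(i). For~(ii), simulate in the same way a binary counter with $k$ digits.
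\end{proof}

\section{Gluing deformed permutahedra}

In this section, we encode several submodular functions, together with equalities between their restrictions to boxes, by a single polymatroid subject to few statements. We repeatedly use the classical fact that a large strictly submodular summand absorbs a bounded perturbation. It plays a similar role in~\cite{Csi97,SV14}.

\subsection{Gluing along a common box}

\begin{lemma}
\label{lem:connector}
Let $F$ be a submodular function on $E$ with $|F|\le\beta$, and let $[P,PD]$ be a box. Define its \defn{connector} by
\[
C(S):=F\big(P\cup(S\cap D)\big)-4\beta\,\mathbf 1[S\not\subseteq PD]\,|S\cap D|-4\beta\,|E|\,|S\ssm D|^2.
\]
Then $C$ is submodular and $F-C$ is constant on the box. Moreover, if $F'$ is submodular, $|F'|\le\beta$, and $F-F'$ is constant on the box, then $\partial_aC\le\partial_aF'$ for all $a\in E$.
\end{lemma}

\begin{proof}
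On the box, $F-C=4\beta|E||P|^2$. For $a\in D$, we have
\[
\partial_aC(S)=\partial_aF\big(P\cup(S\cap D)\big)-4\beta\,\mathbf 1[S\not\subseteq PD].
\]
This is nonincreasing in $S$, so all walls whose direction meets $D$ have nonnegative length. On the other walls, the three terms of $C$ contribute $0$, at least $-4\beta|D|$, and $8\beta|E|$. Thus $C$ is submodular.

If $a\in D$ and $S\subseteq PD$, then $\partial_aC(S)=\partial_aF'(P\cup S)\le\partial_aF'(S)$. In all other cases, $\partial_aC(S)\le-2\beta\le\partial_aF'(S)$.
\end{proof}

Consider a simple graph on $\{1,\dots,p\}$, with $p\ge3$, in which each edge $ij$ carries a box $[P,PD]$ of $E$ with $D\neq\varnothing$. Let $N:=E\sqcup\{y_1,\dots,y_p\}$, and call the new elements \defn{labels}. Let $\Sigma$ consist of the two statements
\begin{equation}
\label{eq:edge}
(y_j,D\mid Py_i)\qquad\text{and}\qquad(y_i,D\mid Py_j)
\end{equation}
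for each edge $ij$. A weighting $\ell$ on $N$ induces weightings $\ell^i(a,b\mid K):=\ell(a,b\mid Ky_i)$ on $E$.

\begin{proposition}
\label{prop:commonBox}
\begin{enumerate}[(i)]
\item If $\ell\le\varepsilon$ on $\Sigma$, then $|\ell^i(w)-\ell^j(w)|\le2\varepsilon$ for every edge $ij$ and every wall $w$ whose corners lie in its box.
\item Let $F_1,\dots,F_p$ be submodular functions on $E$, bounded in absolute value by an integer $\beta\ge1$, such that $F_i-F_j$ is constant on the box of each edge $ij$. Then there is a strictly increasing polymatroid $h$ on $N$ satisfying $\Sigma$, such that $h(Sy_i)-F_i(S)$ is a modular function of $S\subseteq E$ that does not depend on $F_1,\dots,F_p$.
\end{enumerate}
\end{proposition}

\begin{proof}
For~(i), let $w=(a,b\mid K)$. By~\eqref{eq:context}, both $\ell^i(w)$ and $\ell^j(w)$ are within $\varepsilon$ of $\ell(a,b\mid Ky_iy_j)$.

For~(ii), put $\beta':=9\beta|E|^3$, which bounds the absolute value of all connectors. For each set $L$ of labels, define a submodular function on $E$ by
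\[
F_L(S):=\begin{cases}
2\beta|S|&\text{if }L=\varnothing,\\
F_i(S)&\text{if }L=\{y_i\},\\
C_{ij}(S)&\text{if }L=\{y_i,y_j\}\text{ for an edge }ij\text{ with }i<j,\\
-2\beta'|S|&\text{otherwise,}
\end{cases}
\]
where $C_{ij}$ is the connector of $F_i$ for the box of $ij$. We have $\partial_aF_{Ly}\le\partial_aF_L$ for all $a\in E$ and all labels $y\notin L$. This follows from Lemma~\ref{lem:connector} when $Ly$ is an edge, and from the bounds $\beta$ and $\beta'$ otherwise. Now set
\[
f(SL):=F_L(S)-4\beta'|E|\,|L|^2.
\]
Walls with direction in $E$ have nonnegative length because each $F_L$ is submodular. So do walls with exactly one label in their direction, by the previous inequality. The last summand is a permutahedron on the labels. It adds $8\beta'|E|$ to the length of each remaining wall, which suffices since $|F_L|\le2\beta'|E|$. Hence $f$ is submodular.

As $F_i-C_{ij}$ and $F_j-C_{ij}$ are constant on the box, $f$ satisfies~\eqref{eq:edge}. Finally, $f(\varnothing)=0$ and $|f|\le6\beta'|E|p^2$, so that we can take $h(T):=f(T)+13\beta'|E|p^2\,|T|$.
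\end{proof}

\subsection{Gluing along arbitrary faces}

We now allow different boxes, relabelings and translations.

\begin{definition}
A \defn{diagram} on $E$ consists of \defn{nodes} $1,\dots,p$ and a nonempty list of \defn{links}. A link is given by two nodes $i$ and $j$, possibly equal, two boxes $[P,PD]$ and $[P',P'D']$ with $|D|\ge2$, and a bijection $\pi:D\to D'$. It \defn{matches} the wall $(a,b\mid PK)$ of $i$ with the wall $(\pi(a),\pi(b)\mid P'\pi(K))$ of $j$, for all $a,b\in D$ and $K\subseteq D\ssm ab$.

A \defn{realization} is a family of submodular functions $F_1,\dots,F_p$ on $E$ such that, for each link, the function $K\mapsto F_j(P'\pi(K))-F_i(PK)$ is modular on $2^D$. Its \defn{anchors} are the values $F_i(P)$, $F_i(PD)$ and $F_i(Pd)$ for $d\in D$, and the analogous values of $F_j$, for all links.
\end{definition}

\begin{theorem}
\label{thm:gluing}
Given a diagram with $p$ nodes and $q$ links, one can compute in polynomial time a set $N\supseteq E\sqcup\{y_1,\dots,y_p\}$ of size $O(p+q|E|)$ and a list $\Sigma$ of $O(q|E|)$ statements on $N$ with the following properties.
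\begin{enumerate}[(i)]
\item If $\ell$ is a weighting with $\ell\le\varepsilon$ on $\Sigma$, then $|\ell^i(w)-\ell^j(w')|\le12|E|\varepsilon$ whenever a link matches the wall $w$ of $i$ with the wall $w'$ of $j$.
\item Fix an integer $\beta\ge1$. Each realization with all $|F_i|\le\beta$ yields a strictly increasing polymatroid $h$ satisfying $\Sigma$, such that $h(Sy_i)-F_i(S)$ is a modular function of $S\subseteq E$ that does not depend on the realization. The values of $h$ on $N$ and on the corners of $\Sigma$ depend on the realization only through its anchors.
\item If the $F_i$ are integer valued, then so is $h$. It is bounded by $\beta$ times a polynomial in $|N|$, and can be evaluated in polynomial time with oracle access to the $F_i$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $\bar E$ be a disjoint copy of $E$. We replace each link by a path of new nodes, and apply Proposition~\ref{prop:commonBox} to the ground set $E\sqcup\bar E$. Some new nodes carry statements on $E\sqcup\bar E$. These are included in $\Sigma$ after adding the label of the node to their third entry.

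\emph{The path.} Write $D=\{d_1,\dots,d_r\}$, and let $d_k^*$ be the copy of $\pi(d_k)$ in $\bar E$. Put
\[
D_k:=\{d_1^*,\dots,d_k^*,d_{k+1},\dots,d_r\}\qquad\text{and}\qquad J_k:=D_k\ssm d_k^*=D_{k-1}\ssm d_k.
\]
Join $i$ to a new node, the \defn{hub}, by a path with $r$ new inner nodes. Its successive edges carry the boxes $[P,PD_0],\dots,[P,PD_r]$. The $k$th inner node carries the statements
\begin{equation}
\label{eq:step}
(d_k,J_k\mid Pd_k^*)\qquad\text{and}\qquad(d_k^*,J_k\mid Pd_k).
\end{equation}
Join $j$ to the same hub in the same way, using $P'$ and replacing the elements of $D'$ one by one by their copies. The hub carries the statement $(E,\bar E\mid\varnothing)$. The resulting graph is simple, and $N$ and $\Sigma$ have the announced sizes.

\emph{Proof of (i).} We follow a wall along the path. Crossing an edge changes its weight by at most $2\varepsilon$, by Proposition~\ref{prop:commonBox}. At the $k$th inner node, we replace $d_k$ by $d_k^*$ if it occurs in the wall.
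\begin{itemize}
\item If $d_k$ lies in the direction, this costs at most $\varepsilon$, by~\eqref{eq:rename} and~\eqref{eq:step}.
\item If $d_k$ lies in the third entry, we first add $d_k^*$ and then remove $d_k$. This costs at most $2\varepsilon$, by~\eqref{eq:context} and~\eqref{eq:step}.
\end{itemize}
At the hub, the direction lies in $\bar E$, so that removing $P$ costs at most $|P|\varepsilon$ by~\eqref{eq:context}. The total cost is at most $(4r+2+|P|)\varepsilon\le6|E|\varepsilon$. Starting from $w$ and from $w'$, we reach the same wall of the hub.

\emph{Proof of (ii) and (iii).} Extend the $F_i$ to $E\sqcup\bar E$ by ignoring $\bar E$. For a given link, write
\[
F_j(P'\pi(K))-F_i(PK)=\mu_0+\sum_{d_k\in K}\mu_k.
\]
The $\mu_k$ are determined by the anchors, and $|\mu_k|\le4\beta$. Define submodular functions $\Phi_k$ on $D_k$ by $\Phi_0(K):=F_i(PK)$ and, for $K\subseteq J_k$,
\[
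\Phi_k(K):=\Phi_{k-1}(K)\qquad\text{and}\qquad\Phi_k(Kd_k^*):=\Phi_{k-1}(Kd_k)+\mu_k.
\]
To the $k$th inner node we assign the following function, in which $K:=S\cap J_k$:
\[
H_k(S):=\begin{cases}
\Phi_{k-1}(K)&\text{if }d_k\notin S\text{ and }d_k^*\notin S,\\
\Phi_{k-1}(Kd_k)&\text{if }d_k\in S\text{ and }d_k^*\notin S,\\
\Phi_{k-1}(Kd_k)+\mu_k&\text{if }d_k\notin S\text{ and }d_k^*\in S,\\
\Phi_{k-1}(Kd_k)-6\beta&\text{if }d_k\in S\text{ and }d_k^*\in S.
\end{cases}
\]
It satisfies~\eqref{eq:step}, and it restricts to $\Phi_{k-1}$ and $\Phi_k$ on the boxes of the two incident edges. A wall with direction $d_kd_k^*$ has length $\partial_{d_k}\Phi_{k-1}(K)+\mu_k+6\beta$, which is nonnegative because $\partial_{d_k}\Phi_{k-1}\ge-2\beta$. Every other length is zero or a length of $\Phi_{k-1}$. Hence $H_k$ is submodular.

We proceed in the same way from $j$, with all $\mu_k$ replaced by $0$. The two final functions on $D_r$ differ by the constant $\mu_0$. We assign to the hub the function $S\mapsto\Phi_r(S\cap D_r)$, which satisfies its statement. All these functions are bounded by $11\beta|E|$, and Proposition~\ref{prop:commonBox} provides $h$.

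The explicit formulas give~(iii), and show that $h(N)$ does not depend on the realization. At the corners of~\eqref{eq:edge}, of~\eqref{eq:step} and of the statement of the hub, they only involve $\beta$ and the values $\Phi_k(\varnothing)$, $\Phi_k(D_k)$, $\Phi_{k-1}(d_k)$ and $\mu_k$ for the two halves of the path. These are determined by the anchors.
\end{proof}

\section{Wall polytopes and register systems}

We now construct the polytopes to be glued, and use them to simulate linear constraints.

\subsection{Wall polytopes}

For a graph $G$ on $E$, let $\zeta_G(S)$ be minus the number of edges of $G$ contained in $S$. These are the heights of a translate of the graphical zonotope of $G$. A wall has length $1$ if its direction is an edge of $G$, and length $0$ otherwise. For $K\subseteq E$, put $\delta_K(S):=\mathbf 1[S=K]$.

\begin{proposition}
\label{prop:wallPolytope}
Let $w=(a,b\mid K)$ be a wall, and let $G$ be the complete graph on $E$ minus the edge $ab$. Then $\zeta_G-\delta_K$ is submodular, and $w$ is its only wall of positive length in the direction $ab$. We call the corresponding polytope the \defn{wall polytope} of $w$.
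\end{proposition}

\begin{proof}
All lengths of $-\delta_K$ lie in $\{-1,0,1\}$. The only wall in the direction $ab$ which has $K$ as a corner is $w$, and its length is $1$.
\end{proof}

\begin{example}
For $E=\{1,2,3\}$, the wall polytope of $(1,3\mid\varnothing)$ is a translate of the Minkowski sum of the segments $[e_1,e_2]$ and $[e_2,e_3]$ with the standard triangle. This pentagon is the associahedron of J.-L.~Loday, a sum of three shard polytopes.
\end{example}

Minkowski sums of dilated wall polytopes thus realize arbitrary lengths in a given direction. To make faces of different nodes agree, we keep the zonotopal summand fixed and only vary the coefficients of the virtual summands $-\delta_K$. We also need to control two directions at once.

Fix $m\ge3$. Let $A:=\{1,\dots,m\}\times\{0,1\}$, whose \defn{blocks} are the pairs $\{i\}\times\{0,1\}$. A word $x\in\{0,1\}^m$ has the \defn{address} $\hat x:=\{(i,x_i)\mid 1\le i\le m\}$. Let $E:=A\sqcup\{s,t,u\}$. Let $G_1$ be the complete graph on $E$ minus the edges $st$ and $su$, and let $G_2$ be the complete graph minus $st$ and $tu$. For $G\in\{G_1,G_2\}$ and a quadruple $\gamma=(\gamma_\varnothing,\gamma_t,\gamma_u,\gamma_{tu})$ of functions $\{0,1\}^m\to[0,2]$, define
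\[
F[G,\gamma]:=4\zeta_G-\sum_{x\in\{0,1\}^m}\ \sum_{R\subseteq\{t,u\}}\gamma_R(x)\,\delta_{\hat xR}.
\]

\begin{lemma}
\label{lem:nodes}
The function $F[G_1,\gamma]$ is submodular if $\gamma_\varnothing\ge\gamma_t\ge\gamma_{tu}$ and $\gamma_\varnothing\ge\gamma_u\ge\gamma_{tu}$. The function $F[G_2,\gamma]$ is submodular if $\gamma_\varnothing-\gamma_t\ge\gamma_u-\gamma_{tu}\ge0$.
\end{lemma}

\begin{proof}
The double sum takes values in $[0,2]$, so that it changes each length by at most $4$. This settles the directions that are edges of $G$. In the other directions, a wall has length zero unless its third entry meets $A$ in an address $\hat x$. For $b\in\{t,u\}$ with $sb\notin G$, the wall $(s,b\mid\hat xR)$ has length $\gamma_R(x)-\gamma_{Rb}(x)$. For $G=G_2$, the wall $(t,u\mid\hat x)$ has length $(\gamma_\varnothing-\gamma_t-\gamma_u+\gamma_{tu})(x)$, and $(t,u\mid\hat xs)$ has length zero.
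\end{proof}

For a non-edge $ab$ of $G$ and $R\subseteq\{s,t,u\}\ssm ab$, the \defn{port} $\port{a,b\mid R}$ is the box $[R,RAab]$. The \defn{profile} of a port $\port{s,b\mid R}$ is $(\gamma_R,\gamma_{Rb})$, and that of the port $\port{t,u\mid s}$ is $(0,0)$. On a port $\port{a,b\mid R}$ with profile $(\gamma',\gamma'')$, the function $K\mapsto F[G,\gamma](RK)$ equals, up to a modular function,
\begin{equation}
\label{eq:port}
4\zeta_{G'}-\sum_x\big(\gamma'(x)\,\delta_{\hat x}+\gamma''(x)\,\delta_{\hat xb}\big),
\end{equation}
where $G'$ is the complete graph on $Aab$ minus the edge $ab$. We link two ports $\port{a,b\mid R}$ and $\port{a',b'\mid R'}$ by the bijection that fixes $A$ and sends $a$ to $a'$ and $b$ to $b'$. By~\eqref{eq:port}, such a link is realized as soon as the two profiles are equal.

\subsection{Register systems}

\begin{definition}
\label{def:system}
A \defn{register system} consists of a finite set of \defn{registers}, with a distinguished register $o$, and finite lists of moves and gates. A \defn{solution} on $m$ bits assigns a function $\xi_r:\{0,1\}^m\to\R_{\ge0}$ to each register $r$, so that $\xi_o=0$ and
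\begin{itemize}
\item for each \defn{move} $(r,\alpha,r',\alpha')$, where $\alpha$ and $\alpha'$ are bits, $\xi_r(\alpha v)=\xi_{r'}(v\alpha')$ for all $v\in\{0,1\}^{m-1}$,
\item for each \defn{gate} $(r_1,r_2,r_3,r_4)$, we have $\xi_{r_1}+\xi_{r_2}\le\xi_{r_3}+\xi_{r_4}$ pointwise.
\end{itemize}
The registers in a move or in a gate need not be distinct.
\end{definition}

\begin{theorem}
\label{thm:simulation}
Fix a register system. There is an integer $\Lambda$ such that, for $m\ge3$, one can compute in time polynomial in $m$ a set $N$ with $|N|\le\Lambda m$, containing $E$ and a label $y_r$ for each register $r$, and a list $\Sigma$ of at most $\Lambda m$ statements, for which the walls $w_r(x):=(s,t\mid\hat xy_r)$ have the following properties.
\begin{enumerate}[(i)]
\item Let $\ell$ be a weighting with $\ell\le\varepsilon$ on $\Sigma$. Put $\xi_r(x):=\ell(w_r(x))$ and $\eta:=\Lambda m^2\varepsilon$. Then, for all moves and gates,
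\[
\xi_o\le\eta,\qquad|\xi_r(\alpha v)-\xi_{r'}(v\alpha')|\le\eta,\qquad\xi_{r_1}\oplus\xi_{r_2}\le(\xi_{r_3}\oplus\xi_{r_4})+\eta.
\]
\item Each solution $\xi$ with values in $[0,1]$ yields a strictly increasing polymatroid $h_\xi$ satisfying $\Sigma$, in which $w_r(x)$ has length $\xi_r(x)$ for all $r$ and $x$.
\item The polymatroid $h_0$ of the zero solution is integer valued, polynomially bounded, and can be evaluated in polynomial time. Each $h_\xi$ agrees with $h_0$ on $N$, on the corners of $\Sigma$, and on the corners of each $w_r(x)$ other than $\hat xy_r$, while $h_\xi(\hat xy_r)=h_0(\hat xy_r)-\xi_r(x)$.
\end{enumerate}
\end{theorem}

\begin{proof}
We first add the four moves $(o,\alpha,o,\alpha')$, which does not change the solutions.

\emph{The diagram.} There is one node for each register, and there are three nodes $\nin$, $\nmid$ and $\nout$ for each gate. The following table gives the function $F[G,\gamma]$ that we will assign to each node from a solution $\xi$. Within a gate, we abbreviate $\xi_{r_k}$ by $\xi_k$.
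\[
\begin{array}{c|c|c}
\text{node}&G&(\gamma_\varnothing,\ \gamma_t,\ \gamma_u,\ \gamma_{tu})\\\hline
r&G_1&(\xi_r,\ 0,\ 0,\ 0)\\
\nin&G_2&(\xi_3,\ 0,\ \xi_3+\xi_4,\ \xi_4)\\
\nmid&G_1&(\xi_3+\xi_4,\ \xi_4,\ \xi_2,\ 0)\\
\nout&G_2&(\xi_3+\xi_4,\ \xi_2,\ \xi_1,\ 0)
\end{array}
\]
Each gate contributes the eight links between ports listed below, where a register stands for its port $\port{s,t\mid\varnothing}$.
\[
\begin{array}{l|l|c}
\text{first port}&\text{second port}&\text{common profile}\\\hline
\nin\port{s,t\mid\varnothing}&r_3&(\xi_3,\ 0)\\
\nin\port{t,u\mid s}&o&(0,\ 0)\\
\nin\port{s,t\mid u}&\nmid\port{s,t\mid\varnothing}&(\xi_3+\xi_4,\ \xi_4)\\
\nmid\port{s,u\mid t}&r_4&(\xi_4,\ 0)\\
\nmid\port{s,t\mid u}&r_2&(\xi_2,\ 0)\\
\nmid\port{s,u\mid\varnothing}&\nout\port{s,t\mid\varnothing}&(\xi_3+\xi_4,\ \xi_2)\\
\nout\port{t,u\mid s}&o&(0,\ 0)\\
\nout\port{s,t\mid u}&r_1&(\xi_1,\ 0)
\end{array}
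\]
Each move $(r,\alpha,r',\alpha')$ contributes one link from $r$ to $r'$, with $P=\{(1,\alpha)\}$ and $P'=\{(m,\alpha')\}$. The set $D$ consists of $s$, $t$ and the blocks $2,\dots,m$. The bijection $\pi$ fixes $s$ and $t$, and sends $(i,j)$ to $(i-1,j)$.

The numbers of nodes and links do not depend on $m$. We take $N$ and $\Sigma$ from Theorem~\ref{thm:gluing}, and add the wall $w_o(0\dots0)$ to $\Sigma$.

\emph{Proof of (i).} Matched walls have equal weights up to $O(m)\varepsilon$, which gives the bound for moves. Any word is reached from $0\dots0$ by $m$ moves of the register $o$, so that $\xi_o=O(m^2)\varepsilon$.

Now fix a gate and a word $x$, and write $\lesssim$ for an inequality up to an additive term $O(m^2)\varepsilon$. We let a port $\port{a,b\mid R}$ also denote the weight of the wall $(a,b\mid\hat xR)$ at its node. The hexagon relation~\eqref{eq:hex} with $(a,b,c)=(t,s,u)$ gives
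\[
\nin\port{s,t\mid u}\le\nin\port{s,t\mid\varnothing}+\nin\port{t,u\mid s},
\]
and likewise for $\nout$. Using the links, we get $\nmid\port{s,t\mid\varnothing}\lesssim\xi_3$ and $\xi_1\lesssim\nmid\port{s,u\mid\varnothing}$. The hexagon relation with $(a,b,c)=(s,t,u)$ at the node $\nmid$ then yields
\[
\xi_1\oplus\xi_2\ \lesssim\ \nmid\port{s,u\mid\varnothing}\oplus\nmid\port{s,t\mid u}\ =\ \nmid\port{s,t\mid\varnothing}\oplus\nmid\port{s,u\mid t}\ \lesssim\ \xi_3\oplus\xi_4.
\]

\emph{Proof of (ii) and (iii).} Since $\xi\ge0$ and $\xi_1+\xi_2\le\xi_3+\xi_4$, the functions in the first table are submodular by Lemma~\ref{lem:nodes}. The links of the gates are realized because the profiles agree. For a move, the two restricted functions have the same zonotopal part up to a modular function, and the remaining terms agree because $\xi_r(\alpha v)=\xi_{r'}(v\alpha')$. We thus have a realization, bounded by $\beta:=2|E|^2$. Theorem~\ref{thm:gluing} provides $h_\xi$. In it, the wall $w_r(x)$ has length $\xi_r(x)$, and in particular the added wall has length zero.

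In each link, $D$ and $D'$ contain at least two whole blocks. Each anchor is therefore the value at a set that misses a whole block or contains one, and so does not depend on $\xi$. Hence~(iii) follows from Theorem~\ref{thm:gluing} and the first row of the first table.
\end{proof}

\section{Lower bounds}

We apply Theorem~\ref{thm:simulation} to two register systems associated to a machine. Both have a register $q$ for each state, and registers $q_1$ and $q_2$ for each nonhalting state $q$. For $k\in\{1,2\}$, two moves, one for each first bit, require that $\xi_{q_k}(x)=\xi_{q'}(x')$, where $(q',x')$ is the $k$th successor of $(q,x)$. Both systems have the gate $\xi_q+\xi_o\le\xi_o+\xi_o$ for each accepting state $q$. We denote the initial state of Lemma~\ref{lem:machines} by $q_{\mathrm{in}}$ from now on, and we call $\xi_q(x)$ the \defn{value} of the configuration $(q,x)$.

\subsection{Implication, extension and the polymatroid bound}

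The \defn{plain system} has the additional gates
\begin{align*}
\xi_q+\xi_o&\le\xi_{q_k}+\xi_o&&\text{for $q$ existential and $k\in\{1,2\}$,}\\
\xi_q+\xi_o&\le\xi_{q_1}+\xi_{q_2}&&\text{for $q$ universal.}
\end{align*}

\begin{proposition}
\label{prop:BCDE}
Problems \textup{(B)}, \textup{(C)}, \textup{(D)} and \textup{(E)} are $\EXP$-hard.
\end{proposition}

\begin{proof}
Let $\mathcal L\in\EXP$, and take the machine of Lemma~\ref{lem:machines}\,(i). Given an input $\omega$, compute $x:=x(\omega)$, apply Theorem~\ref{thm:simulation} to the plain system, and put $w:=w_{q_{\mathrm{in}}}(x)$.

Assume that $\omega\in\mathcal L$, and let $\ell$ be any weighting vanishing on $\Sigma$. By Theorem~\ref{thm:simulation}\,(i) with $\varepsilon=0$ and induction, all accepted configurations have value zero. Hence $\ell(w)=0$.

Assume that $\omega\notin\mathcal L$. Give the value $0$ to the accepted configurations and the value $1$ to all others, and let the moves determine the registers $q_k$. This is a solution $\xi$. The polymatroid $h_\xi$ satisfies $\Sigma$ but not $w$, and so does the semigraphoid of its walls of length zero.

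Therefore $\omega\in\mathcal L$ if and only if $\Sigma$ implies $w$, both in the sense of~(B) and in the sense of~(C).

For~(D), list $N$, the corners of $\Sigma$ and the corners of $w$. Prescribe the value $b_S:=h_0(S)$ on each listed set $S$, except that the value on the smallest corner of $w$ is lowered by $1$. Any extension satisfies $\Sigma$ and gives length $1$ to $w$. Hence there is no submodular extension if $\omega\in\mathcal L$. If $\omega\notin\mathcal L$, the polymatroid $h_\xi$ is an extension, by Theorem~\ref{thm:simulation}\,(iii). This suffices, since $\EXP$ is closed under complement.

For~(E), impose $h(S)-h(\varnothing)\le b_S$ and $h(N)-h(S)\le b_N-b_S$ for each listed set $S$. The right hand sides are nonnegative, because $h_0$ is integer valued and strictly increasing. A polymatroid satisfies these constraints and $h(N)\ge b_N$ if and only if it takes all the prescribed values.
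\end{proof}

\subsection{Shannon inequalities}

To turn an implication into a single inequality, we must add the premises with a large multiplier. The plain system is not suitable for this, as errors can double at each step (see Remark~\ref{rem:multiplier}). We therefore replace conjunctions by averages, as was done for Markov decision processes in~\cite{PT87}, and we halve the values at each step.

The \defn{damped system} has one more register $q_*$ for each nonhalting state $q$. Instead of the gates of the plain system, it has the gates
\begin{align*}
\xi_{q_*}+\xi_{q_*}&\le\xi_{q_k}+\xi_{q_k}&&\text{for $q$ existential and $k\in\{1,2\}$,}\\
\xi_{q_*}+\xi_{q_*}&\le\xi_{q_1}+\xi_{q_2}&&\text{for $q$ universal,}\\
\xi_q+\xi_q&\le\xi_{q_*}+\xi_o&&\text{for $q$ nonhalting.}
\end{align*}

\begin{proposition}
\label{prop:A}
Problem \textup{(A)} is $\EXP$-hard.
\end{proposition}

\begin{proof}
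Keep the previous notation, but apply Theorem~\ref{thm:simulation} to the damped system. We claim that $\omega\in\mathcal L$ if and only if all polymatroids $h$ satisfy
\begin{equation}
\label{eq:shannon}
4\Lambda m^2\sum_{\sigma\in\Sigma}\ell_h(\sigma)-\ell_h(w)\ \ge\ 0.
\end{equation}

Let $h$ be a polymatroid, and apply Theorem~\ref{thm:simulation}\,(i) with $\varepsilon:=\sum_{\sigma\in\Sigma}\ell_h(\sigma)$. We show by induction that accepted configurations have value at most $4\eta$. For an accepting state, the value is at most $2\eta$. Otherwise, the registers $q_k$ corresponding to accepted successors are at most $5\eta$ at the given word. Then $\xi_{q_*}\le 11\eta/2$, and thus $2\xi_q\le15\eta/2$. Hence~\eqref{eq:shannon} holds when $\omega\in\mathcal L$.

Assume now that $\omega\notin\mathcal L$. The configurations reachable from $(q_{\mathrm{in}},x)$ form a finite acyclic graph, on which we define values by backward induction:
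\begin{itemize}
\item an accepting configuration has value $0$, and a rejecting one has value $1$,
\item an existential configuration has half of the minimum of the values of its successors,
\item a universal configuration has half of the average of the values of its successors.
\end{itemize}
All other configurations have value $0$. The moves determine $\xi_{q_1}$ and $\xi_{q_2}$, and we let $\xi_{q_*}$ be their minimum or their average, according to the type of $q$. This is a solution with values in $[0,1]$, and a reachable configuration has value zero only if it is accepted. Thus $h_\xi$ satisfies $\Sigma$ and gives a positive length to $w$, so that it violates~\eqref{eq:shannon}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Problems (A), (B), (D) and (E) are linear programs with $2^n$ variables and $O(n^22^n)$ constraints besides the input. Problem~(C) is solved by closing a set of walls under the semigraphoid rule. All five are therefore in $\EXP$. They are $\EXP$-hard by Propositions~\ref{prop:BCDE} and~\ref{prop:A}, whose instances have $O(n)$ subsets and polynomially bounded integers.

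By the time hierarchy theorem~\cite{HS65}, some language is decidable in time $2^{O(|\omega|)}$ but not in time $O(2^{|\omega|})$. For this language, our reductions have $n\le\kappa|\omega|$ for a constant $\kappa$. The last assertion follows with $c=1/(2\kappa)$.
\end{proof}

\subsection{Elongated rays}

We finally consider the machine of Lemma~\ref{lem:machines}\,(ii). Its computation has $T\ge2^k$ steps, and Theorem~\ref{thm:simulation} gives a ground set of size $O(k)$. Let $w_0$ and $w_T$ be the walls of the first and last configurations.

\begin{remark}
\label{rem:multiplier}
Declare all nonhalting states universal, and use the plain system. Then $\Sigma$ and $w_T$ together imply $w_0$. On the other hand, we obtain a solution by giving the value $2^{-j}$ to the $j$th configuration of the computation and the value $0$ to all others. Hence, if the inequality $\ell_h(w_0)\le\mu\big(\ell_h(w_T)+\sum_{\sigma\in\Sigma}\ell_h(\sigma)\big)$ is of Shannon type, then $\mu\ge2^T$. An implication with $O(n)$ premises can thus require a doubly exponential multiplier.
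\end{remark}

\begin{proposition}
\label{prop:rays}
There is $c>0$ such that $2^{2^{cn}}\le\lambda_n\le2^{2^n}$ for all large $n$.
\end{proposition}

\begin{proof}
The polymatroid cone is defined by inequalities with at most four nonzero coefficients, all equal to $\pm1$. By Cramer's rule and Hadamard's inequality, each ray contains a nonzero integer vector with entries at most $2^{2^n}$. This gives the upper bound.

For the lower bound, use the damped system, and write $w_0=(s,t\mid K_0)$. By Theorem~\ref{thm:simulation}\,(i), every polymatroid $g$ satisfying $\Sigma$ has
\begin{equation}
\label{eq:decay}
2^T\,\ell_g(w_0)\le\ell_g(w_T)\le g(s).
\end{equation}
By the proof of Proposition~\ref{prop:A}, one such polymatroid $h$ has $\theta:=\ell_h(w_0)>0$. It remains to turn this length into a singleton value.

Add two elements $y$ and $e$ to $N$, and put $K_1:=K_0y$. Consider the polymatroids $g$ on $Nye$ which satisfy $\Sigma$ and $(y,st\mid K_0)$, and for which
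\[
\partial_eg(\varnothing)=\partial_eg(K_1)\qquad\text{and}\qquad\partial_eg(K_1s)=\partial_eg(K_1t)=0.
\]
They form a face $\mathcal F$ of the polymatroid cone. For $g\in\mathcal F$, we have $\ell_g(s,e\mid K_1t)=0$, so that~\eqref{eq:hex} and~\eqref{eq:context} give
\[
g(e)=\ell_g(s,e\mid K_1)\le\ell_g(s,t\mid K_1)=\ell_g(w_0).
\]
Together with~\eqref{eq:decay}, this shows that $2^Tg(e)\le g(s)$ on $\mathcal F$.

We now construct $f\in\mathcal F$ with $f(e)>0$. Let $C$ be the connector of $h$ for the box $[K_0,K_0st]$. For $S\subseteq N$, set $f(S):=h(S)$ and $f(Sy):=C(S)$. By Lemma~\ref{lem:connector}, this function is submodular and satisfies $\Sigma$ and $(y,st\mid K_0)$. By the formula for $C$, all its walls $(s,t\mid K)$ with $y\in K$ have length $\theta$. After adding a large multiple of the cardinality, we may assume that $\partial_af\ge\theta$ for all $a\in Ny$.

For $S\subseteq Ny$, let $\chi(S):=0$ if $S$ contains $K_1s$ or $K_1t$, and $\chi(S):=1$ otherwise. Set $f(Se):=f(S)+\theta\chi(S)$. Since $\chi$ is nonincreasing, the walls whose direction contains $e$ have nonnegative length. A wall $(a,b\mid K)$ has negative length for $\chi$ only if $\chi(K)=1$ and $\chi(Ka)=\chi(Kb)=0$. In this case $K\supseteq K_1$ and $ab=st$, and the length $-1$ for $\chi$ is compensated by the length $\theta$ for $f$. Hence $f$ is a polymatroid. It lies in $\mathcal F$, and $f(e)=\theta$.

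It follows that some ray of $\mathcal F$ is spanned by a polymatroid $g$ with $g(e)>0$, and then $g(s)/g(e)\ge2^{2^k}$. The ground set has $O(k)$ elements, and adding elements of rank zero preserves extremality. This gives the bound for all large $n$.
\end{proof}

\section*{Concluding remarks and further directions}

\para{Entropic functions}
The polymatroids that we construct need not be entropic. Our results concern what follows from Shannon's basic inequalities, and they do not decide whether the validity of unconditional information inequalities for all random variables is decidable.

\para{Approximation and special programs}
The reduction for the polymatroid bound concerns its exact value, and we have not shown that it is hard to approximate. We also do not know whether Theorem~\ref{thm:gluing} can be adapted to the more constrained programs that define the submodular width of a hypergraph or the Shannon bounds in secret sharing and network coding.

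\para{Exponents}
We have not optimized the constants $c$. In particular, Proposition~\ref{prop:rays} shows that $\log\log\lambda_n=\Theta(n)$, and it leaves open whether $\log\lambda_n$ is of order $2^n$.

\end{document}
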